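# Wigner–Dyson–Mehta universality with $1+\varepsilon$ moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalue spacings of a real symmetric matrix with i.i.d. entries follow the GOE law whenever the entries are non-constant and have a finite moment of some order $p>1$. The exponent $1$ is optimal. The result extends to non-identically distributed entries and to large deterministic deformations. For entries in the domain of attraction of a stable law of index $\alpha\in(1,2]$, we prove convergence to the GOE point process at every bulk energy. This includes Wigner matrices with only a finite variance, for which we also obtain the local semicircle law and complete delocalization in the bulk.

## 1. Introduction

Let $H$ be an $N\times N$ real symmetric matrix with independent entries $H_{ij}$, $i\le j$, and eigenvalues $\lambda_1\le\dots\le\lambda_N$. We do not normalize the entries. How many moments are needed for the fine structure of the spectrum to be universal?

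### Previous results

* Götze and Tikhomirov [GT] proved a local semicircle law, and the Kolmogorov rate $N^{-1}\log^5N$, under eight moments. The local law was later obtained under four moments [GNT].
* The Wigner–Dyson–Mehta conjecture asserts that local bulk statistics are those of the GOE; see [EY] for its resolution for light tails. It was proved under $4+\varepsilon$ moments in [EKYY]. The best general result I know of is Aggarwal's [A], under $2+\varepsilon$ moments. He explicitly left open the case of i.i.d. entries with only a finite variance. Johansson [J] had treated finite variance for complex matrices with a GUE component of order one.
* For entries attracted to an $\alpha$-stable law, Tarquini, Biroli and Tarzia [TBT] predicted GOE statistics at all energies when $1\le\alpha<2$. Aggarwal, Lopatto and Yau [ALY] proved this for $\alpha\in(1,2)$ and $E\ne0$, and at small energies for almost all $\alpha\in(0,2)$. They require symmetric entries that differ from an exactly stable variable by a variable of finite variance.

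### Results

Let $\mathrm{Sine}_1$ be the GOE bulk point process with unit intensity. Let $\mathsf g_1,\mathsf g_2,\dots$ be its successive gaps under the Palm measure, so that $\mathsf g_1$ has the Gaudin–Mehta law.

**Theorem 1.** *Assume the following, where $H'$ is an independent copy of $H$ and the constants do not depend on $N$.*

* **(ND)** *For some $c_0>0$ and all $i<j$, $\ \mathbb P(c_0\le|H_{ij}-H'_{ij}|\le 1/c_0)\ge c_0$.*
* **(S)** *For some $\gamma\in(0,\frac12)$, $\ N^{-1}\#\{j:|\lambda_j|>N^{1-\gamma}\}\to0$ in probability.*

*Fix $\kappa\in(0,\gamma)$, put $J=\lfloor N^\kappa\rfloor$, and let $\Delta_j=(\lambda_{j+J}-\lambda_j)/J$ be the local mean spacing. For every $k$ and every bounded continuous $\Phi:\mathbb R^k\to\mathbb R$, with the convention $0/0=0$,*
$$\frac1N\sum_{j\le N-J}\Phi\Big(\frac{\lambda_{j+1}-\lambda_j}{\Delta_j},\dots,\frac{\lambda_{j+k}-\lambda_{j+k-1}}{\Delta_j}\Big)\longrightarrow\mathbb E\,\Phi(\mathsf g_1,\dots,\mathsf g_k)\quad\text{in probability.}\tag{1.1}$$
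*Condition (S) holds whenever $H=D+X$, where $D$ is deterministic, $\|D\|\le N^{1-\varepsilon}$ and $\sup_{N,i,j}\mathbb E|X_{ij}|^{1+\varepsilon}<\infty$ for some $\varepsilon>0$.*

In particular, (1.1) holds for i.i.d. entries with **any non-constant law having a finite moment of order $1+\varepsilon$**. No symmetry, smoothness or tail regularity is needed, and no limiting spectral distribution is assumed to exist. The exponent cannot be lowered.

**Theorem 2.** *There is a non-constant law with finite moments of every order $p<1$ such that (1.1) fails for i.i.d. entries with this law.*

Now let the off-diagonal entries be i.i.d. copies of a variable $X$ in the domain of attraction of an $\alpha$-stable law, $1<\alpha\le2$. Let the diagonal entries be i.i.d. with any law. Choose $a_N\to\infty$ with $N\mathbb P(|X|>a_N)\to1$ if $\alpha<2$, and with $N\operatorname{Var}(X1_{|X|\le a_N})\sim a_N^2$ if $\alpha=2$. Then $a_N=N^{1/\alpha+o(1)}$.

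The spectral distribution of $H/a_N$ converges in probability to a law $\mu_\alpha$. For $\alpha<2$ see [BG, BCC]. For $\alpha=2$ the limit is the semicircle law, by truncation, the rank inequality and [BS, Theorem 2.9]. Let $m_\alpha$ be the Stieltjes transform of $\mu_\alpha$.

Call $E$ a *bulk energy* if $m_\alpha(E+i0)$ exists in $\mathbb C$ and $\varrho_\alpha(E):=\pi^{-1}\operatorname{Im}m_\alpha(E+i0)>0$. For $\alpha=2$ this means $|E|<2$. For $\alpha<2$, the energy $0$ and $\mu_\alpha$-almost every energy are bulk energies [BCC].

**Theorem 3.** *In this setting, at every bulk energy $E$,*
$$\sum_j\delta_{N\varrho_\alpha(E)(\lambda_j/a_N-E)}\Rightarrow\mathrm{Sine}_1 .$$
*If $X$ has finite variance, the following also holds for every compact $\mathcal K\subset(-2,2)$ and $\varepsilon>0$, with probability tending to one. Every interval $I\subset\mathcal K$ of length at least $N^{\varepsilon-1}$ contains $(1+o(1))N\mu_2(I)$ eigenvalues of $H/a_N$. Every unit eigenvector of $H/a_N$ with eigenvalue in $\mathcal K$ has sup norm at most $N^{\varepsilon-1/2}$.*

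Here $\Rightarrow$ is convergence in law for the vague topology. We do not claim convergence of correlation functions, and the endpoint $p=1$ between Theorems 1 and 2 remains open.

### Method

We write $H=A+W$, where, given $A$ and the moduli $|W_{ij}|$, the matrix $W$ consists of bounded entries with independent signs. The heavy tails are all in $A$, whose structure we never analyse. The conditional variances of $W$ may vanish and are correlated with $A$, but we show that they act like a constant. Universality then holds wherever the free convolution of $A$ with a semicircle law satisfies two simple bounds (Theorem 4). Under (S), these bounds hold on almost all of its mass.

Extracting signs is a classical device from concentration-function theory; see [AGKW]. Conditioning on large entries appears in [A, ALY]. Our local law has the weighted form proved by Cipolloni, Erdős and Henheik [CEH] for arbitrary deformations of an i.i.d. Wigner matrix. That result does not cover our $W$, so we give a proof, using the high-moment method of [HKR]. Section 4 follows the continuity argument of [BY]. The one deep external input is the theorem of Landon, Sosoe and Yau [LSY], stated in Section 5.

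### Conventions

We put $\ell=\log^2N$. The matrix $\Gamma$ is an independent GOE matrix with $\mathbb E\Gamma_{ij}^2=1+\delta_{ij}$. We write $X\prec Y$ if $\mathbb P(|X|>N^\epsilon Y)\le N^{-D}$ for all $\epsilon,D>0$ and large $N$, uniformly in deterministic parameters. For vectors $u,v$ we write $B_{uv}=u^TBv$; an index $i$ stands for $e_i$.

We use these standard facts about $\mathrm{Sine}_1$, which follow from its explicit correlation functions and gap probabilities [M]. It is simple, stationary, ergodic and determined by its correlation functions. Its gaps have all moments, and $\mathbb P(\mathsf g_1\le\delta)=O(\delta^2)$.

## 2. Hidden signs and regular energies

**Lemma 2.1.** *Let $X,X'$ be i.i.d., $Z=(X-X')/2$, and $0<v\le\mathbb E[Z^2;|Z|\le b]$. On an extended probability space, $X=Y+\sigma\sqrt s$, where $0\le s\le b^2$, $\mathbb Es=v$, and $\sigma$ is a uniform sign independent of $(Y,s)$.*

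*Proof.* Let $B$ be an independent event of probability $v/\mathbb E[Z^2;|Z|\le b]$. Put $(Y,s)=((X+X')/2,Z^2)$ on $B\cap\{|Z|\le b\}$, and $(Y,s)=(X,0)$ elsewhere. Let $\sigma=\operatorname{sgn}Z$ if $s>0$, and let $\sigma$ be an independent sign otherwise. On $\{s>0\}$, exchanging $X$ and $X'$ preserves $(Y,s)$ and reverses $\sigma$. ∎

Under (ND), after multiplying $H$ by a constant, we therefore have
$$H=A+W,\qquad W_{ij}=\sigma_{ij}\sqrt{s_{ij}},\qquad 0\le s_{ij}\le C,\qquad \mathbb Es_{ij}=1\ (i\ne j),\qquad s_{ii}=0.\tag{2.1}$$
The pairs $(A_{ij},s_{ij})$ and the signs are all independent, up to symmetry. We call $(A,s)$ the *environment*. Put $\Xi_{ij}=s_{ij}-1$ and $M=M(\omega)=(A-\omega)^{-1}$.

The environment is *good* if
$$\Big|\sum_j\Xi_{ij}M_{jj}\Big|\le\ell\,(1+\|M\|_{HS})\quad\text{for all } i,\ \operatorname{Im}\omega\ge1,\ |\omega|\le N^3,\tag{2.2}$$
$$|u^T\Xi v|\le\ell\,(\|u\|_1\|v\|_2+\|u\|_2\|v\|_1)\quad\text{for all }u,v\in\mathbb C^N.\tag{2.3}$$

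**Lemma 2.2.** *The environment is good with probability $1-o(1)$.*

*Proof.* Let $M^{(i)}$ be the resolvent of $A$ with row and column $i$ set to zero. It is independent of $(s_{ij})_j$. The difference $M-M^{(i)}$ has rank at most $2$ and norm at most $2$, hence trace norm at most $4$. Hoeffding's inequality for $\sum_{j\neq i}\Xi_{ij}M^{(i)}_{jj}$ and a polynomial net in $\omega$ give (2.2).

Hoeffding's inequality and a union bound give, simultaneously for all index sets $I,I'$,
$$|1_I^T\Xi1_{I'}|\le C\sqrt{\log N}\,\big(|I|\,|I'|^{1/2}+|I|^{1/2}|I'|\big).$$
For $u\ge0$ write $u=\int_0^\infty1_{\{u>r\}}dr$. Then $\int|\{u>r\}|\,dr=\|u\|_1$. With $u^*$ the decreasing rearrangement,
$$\int|\{u>r\}|^{1/2}dr\le\sum_k u_k^*/\sqrt k\le C\sqrt{\log N}\,\|u\|_2 .$$
Splitting complex vectors into four nonnegative parts proves (2.3). ∎

For $\omega\in\mathbb C_+$ put
$$y=\operatorname{Im}\omega,\qquad m=\operatorname{Tr}M,\qquad z=z(\omega)=\omega-m,\qquad \eta=\operatorname{Im}z=y\,(1-\operatorname{Tr}|M|^2).$$

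**Definition.** A real number $E$ is *$\gamma$-regular* if $E=z(\omega_0)$ for some $\omega_0$ with $|\omega_0|\le N^2$ and
$$\rho:=\operatorname{Im}\omega_0\ge N^\gamma,\qquad \operatorname{Tr}|M(\omega_0)|\le\ell\rho .$$
In that case $\operatorname{Tr}|M(\omega_0)|^2=1$, so $\rho\le\sqrt N$.

**Theorem 4.** *Fix $\gamma>0$. For every deterministic sequence of good environments and $\gamma$-regular energies, with only the signs random,*
$$\sum_j\delta_{\rho(\lambda_j-E)/\pi}\Rightarrow\mathrm{Sine}_1 .$$

Since the sequence is arbitrary, the convergence is uniform over such environments and energies. We fix such a sequence until the end of Section 5. Let
$$\mathcal S=\{\omega:\ |\operatorname{Re}(\omega-\omega_0)|\le\rho/2,\ \ \rho/2\le y\le N^2\}.$$

**Lemma 2.3.** *If $\omega\in\mathcal S$ and $\eta\ge0$, then*
$$\operatorname{Tr}|M|\le3\ell\rho,\qquad \operatorname{Tr}|M|^2\le1,\qquad |z'|\le2,\qquad \partial_y\eta=\operatorname{Re}(1-\operatorname{Tr}M^2)\ge c\,\ell^{-2}.$$
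*Every point within distance $1$ of $E$ equals $z(\omega)$ for some $\omega$ with $|\omega-\omega_0|\le\ell^3$.*

*Proof.* On $\mathcal S$ we have $|M|\le3|M(\omega_0)|$. The condition $\eta\ge0$ means that $a:=\operatorname{Tr}|M|^2\le1$, and $z'=1-\operatorname{Tr}M^2$. Hölder's inequality gives $a^3\le(\operatorname{Tr}|M|)^2\operatorname{Tr}|M|^4$. Hence
$$\operatorname{Re}z'=1-a+2y^2\operatorname{Tr}|M|^4\ge1-a+ca^3\ell^{-2}\ge c'\ell^{-2}.$$
Finally, $|z''|\le2\operatorname{Tr}|M|^3\le C/\rho$ on $\mathcal S$. Rouché's theorem on the circle $|\omega-\omega_0|=\ell^3$ gives the last claim. ∎

## 3. The local law

We need the local law for all the matrices
$$A+\sqrt{1-r}\,W+\sqrt{r'}\,\Gamma,\qquad 0\le r,r'\le1/\rho .$$
In this section only, $W$ denotes the whole random part, and $s_{ij}$ denotes $(1-r)s_{ij}+r'$. Thus $\mathbb EW_{ij}^2=(1+\delta_{ij})s_{ij}$. By (2.2), (2.3) and Lemma 2.3, the new $\Xi_{ij}=s_{ij}-1$ satisfy, for $\omega\in\mathcal S$ with $\eta\geq0$,
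$$\sum_j\Xi_{ij}M_{jj}\prec1,\qquad |u^T\Xi v|\le\ell(\|u\|_1\|v\|_2+\|u\|_2\|v\|_1)+\rho^{-1}\|u\|_1\|v\|_1.\tag{3.1}$$

Let $\partial_{ij}$ be the derivative in the direction $e_ie_j^T+e_je_i^T$. Since $W_{ij}$ is symmetrically distributed, Taylor expansion at $W_{ij}=0$ gives
$$\mathbb E[W_{ij}f]=s_{ij}\,\mathbb E\,\partial_{ij}f+O\big(\mathbb E\big[W_{ij}^2(W_{ij}^2+s_{ij})\sup|\partial_{ij}^3f|\big]\big).\tag{3.2}$$
The supremum is over replacements of $W_{ij}=W_{ji}$ by a number of smaller modulus.

Put $G=(A+W-z)^{-1}$, $[u]=\|Mu\|_2$ and $q_i=[e_i]$. Then $[u]\le\|u\|_2/y$ and $\sum_i q_i^2\le1$.

**Proposition 3.1.** *Fix $0<\tau\le\gamma$. Uniformly in deterministic $u,v\in\mathbb C^N$ and in $\omega\in\mathcal S$ with $\eta\ge N^\tau/\rho$,*
$$(G-M)_{uv}\prec N^{-\tau/8}\,y\,[u][v].\tag{3.3}$$

*Proof.* Put $\psi=N^{-\tau/4}$, so that $1/y$ and $1/(y\eta)$ are at most $2\psi^4$. In Steps 1–3 we assume that
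$$(G-M)_{uv}\prec\phi\,y[u][v]\quad\text{for all deterministic }u,v,\tag{3.4}$$
where $1\le\phi\le N^{\tau/2}$. We write $X\lesssim Y$ for $X\prec\phi^CY$ with an absolute constant $C$.

We shall use the identities
$$G-M=-M(W+m)G=-G(W+m)M.\tag{3.5}$$
They give $\|Gu\|_2\le(1+\|W+m\|/\eta)[u]$. This polynomial bound lets us discard exceptional events inside expectations.

**Step 1: consequences of (3.4).** We have $\operatorname{Im}M=y|M|^2$ and the Ward identity $\|Gu\|_2^2=\operatorname{Im}G_{\bar uu}/\eta$. Hence
$$G_{uv}\lesssim[u]\|v\|_2,\qquad G_{ab}\lesssim\sqrt{q_aq_b},\qquad \sum_a|G_{aa}|\lesssim y,\qquad \|Gu\|_2\lesssim\sqrt{y/\eta}\,[u].\tag{3.6}$$
In particular $\|Gu\|_2\lesssim\psi y[u]$.

Let $\widetilde G$ be the resolvent after $W_{ij}$ is changed by at most $\ell$. Since $G_{ab}\prec\phi/y$, the resolvent identity gives first $\widetilde G_{iv},\widetilde G_{jv}\lesssim[v]$, and then $(\widetilde G-G)_{uv}\lesssim[u][v]$. So (3.4), with a fixed power of $\phi$, and its consequences also hold for $\widetilde G$. They may therefore be used inside the supremum in (3.2).

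**Step 2: the noise term.** Normalize $[u]=[v]=1$. Let $w=Mu$, a unit vector, and let $w^j=(s_{ij}w_i)_i$, so that $\|w^j\|_2\le C$. Define
$$Q=w^TWGv+\sum_jG_{jj}G_{w^jv}=-(G-M)_{uv}-mG_{wv}+\sum_jG_{jj}G_{w^jv}.\tag{3.7}$$
We claim that $Q\lesssim\psi y$.

Write $\partial=\partial_{ij}$ and $\hat e_l=e_l/q_l$. Then
$$\partial Q=-\partial G_{uv}-\frac my\,\partial G_{yw,v}+\sum_l\frac{G_{ll}}y\,\partial G_{yw^l,v}+\sum_lq_l^2\,G_{w^lv}\,\partial G_{\hat e_l\hat e_l}.\tag{3.8}$$
This is a combination of terms $\partial G_{u'v'}$ with deterministic vectors satisfying $[u'],[v']\le C$. The coefficients do not depend on $(i,j)$. Since $G_{ll}\lesssim|M_{ll}|+yq_l^2$, they are dominated by deterministic weights of total mass $\lesssim1$.

Put $h_a=|(Mu)_a|+|(Mv)_a|+yq_a$. Then $\|h\|_\infty\le C$ and $\|h\|_2\le Cy$. Moreover $G_{ua},G_{av}\lesssim h_a$ and $G_{ab}\lesssim\sqrt{h_ah_b}/y$. Each derivative adds one resolvent entry, one index $i$ and one index $j$. Therefore
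$$\partial^kG_{uv}\lesssim y^{1-k}h_ih_j\ \ (1\le k\le3),\qquad \partial^kG_{jv}\lesssim y^{-k}h_j\ \ (0\le k\le2),\qquad \partial^3G_{jv}\lesssim y^{-3}h_ih_j^2 .$$
The first bound applies to each pair $u',v'$ in (3.8), with its own $h$. By Leibniz's rule there is thus a deterministic array $b_{ij}$ such that
$$\partial^kQ\lesssim y^{1-k}b_{ij}\ \ (1\le k\le3),\qquad 0\le b_{ij}\le1,\qquad \sum_{ij} b_{ij}^2\le y^4 .$$
In particular, the replacements in (3.2) change $Q$ by $\lesssim1$.

Fix $p\ge2$, put $P=Q^{p-1}\bar Q^p$, and apply (3.2) to $\sum_{ij}w_i\,\mathbb E[W_{ij}G_{jv}P]$. The second sum in the definition of $Q$ cancels, leaving
$$\mathbb E|Q|^{2p}=-\mathbb E\sum_jG_{w^jj}G_{jv}P+\mathbb E\sum_{ij}w_is_{ij}G_{jv}\,\partial_{ij}P+\text{remainder}.$$
By (3.6), the first sum satisfies $\sum_j|G_{w^jj}G_{jv}|\lesssim\sum_jq_j|G_{jv}|\lesssim\psi y$. For the second sum we use (3.8) and
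$$\sum_{ij}w_is_{ij}G_{jv}\,\partial_{ij}G_{u'v'}=-\sum_jG_{jv}\big(G_{u'w^j}G_{jv'}+G_{u'j}G_{w^jv'}\big)\lesssim(\psi y)^2 .$$
The same bound holds with $\overline{G_{u'v'}}$ in place of $G_{u'v'}$.

In the remainder, suppose $k$ derivatives fall on $G_{jv}$ and the other $3-k$ fall on $n$ distinct factors of $P$. The coefficient of $(1+|Q|)^{2p-1-n}$ is then bounded by
$$\sum_{ij}|w_i|\,y^{-3}h_ih_j^2\le C\quad(n=0),\qquad \sum_{ij}|w_i|\,y^{-k}h_j\,y^{n-3+k}b_{ij}\le Cy^n\quad(1\le n\le3).$$
Since $y^n\le C(\psi y)^{n+1}$ for $n\le3$, we obtain
$$\mathbb E|Q|^{2p}\lesssim\sum_{n=1}^4(\psi y)^n\,\mathbb E(1+|Q|)^{2p-n}.$$
As $p$ is arbitrary, Young's and Markov's inequalities give $Q\lesssim\psi y$.

**Step 3: stability.** Put $d_j=(G-M)_{jj}$ and $\theta=\|d\|_1/y$. By (3.4), $\theta\lesssim1$ and $\|d\|_2\lesssim1$.

We have $\sum_jM_{jj}G_{w^jv}-mG_{wv}=G_{\tilde wv}$, where $\tilde w_i=w_i\sum_j\Xi_{ij}M_{jj}$. By (3.1) and (3.6), this is $\lesssim1$. Dropping the normalization, (3.7) now gives
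$$(G-M)_{uv}-\sum_jd_jG_{w^jv}\lesssim\psi y[u][v],\qquad\text{hence}\qquad (G-M)_{uv}\lesssim(\theta+\psi)\,y[u][v].\tag{3.9}$$
The second bound yields $(G-M)_{w^jv}\lesssim(\theta+\psi)[u][v]$. Insert this into the first bound with $u=v=e_a$:
$$d_a-(M^2)_{aa}\sum_jd_j-\sum_iM_{ai}^2(\Xi d)_i\lesssim(\theta^2+\psi)\,y\,q_a^2 .$$
The vector $(q_i^2)$ has $1$-norm at most $1$ and $2$-norm at most $1/y$. By (3.1),
$$\sum_{a,i}|M_{ai}|^2|(\Xi d)_i|=\sum_iq_i^2|(\Xi d)_i|\prec\|d\|_2+\|d\|_1/\rho\lesssim\psi y .$$
Therefore
$$\sum_a\Big|d_a-(M^2)_{aa}\sum_jd_j\Big|\lesssim(\theta^2+\psi)y.$$
Since $|1-\operatorname{Tr}M^2|\ge c\ell^{-2}$, the same bound holds for $\sum_jd_j$. Since $\sum_a|(M^2)_{aa}|\le1$, we conclude that
$$\theta\lesssim\theta^2+\psi.\tag{3.10}$$

**Step 4: descent.** Fix $\operatorname{Re}\omega$. By Lemma 2.3, $\eta$ increases with $y$. At $y=N^2$, (3.3) follows by iterating (3.5) once, because $\|W+m\|\prec N$.

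Suppose (3.3) holds at $\omega_1$, and mark the quantities there by a subscript $1$. Let $z$ be any point with $|z-z_1|\prec\eta_1$ and $0<\eta=\operatorname{Im}z\le\eta_1$. The resolvent and Ward identities give
$$|(G(z)-G_1)_{uv}|\le|z-z_1|\Big(1+\frac{|z-z_1|}\eta\Big)\|G_1u\|_2\|G_1v\|_2\prec\frac{\eta_1}\eta\,y_1[u]_1[v]_1.\tag{3.11}$$

Take $\omega$ in the domain below $\omega_1$ with $\eta\ge N^{-\delta}\eta_1$. Lemma 2.3 gives $|z-z_1|\le2(y_1-y)\prec\eta_1$, so $y_1\prec N^\delta y$. Also $[u]_1\le[u]$ and $|(M-M_1)_{uv}|\le y_1[u][v]$. Hence (3.4) holds on this whole segment with $\phi=N^{2\delta}$.

By a net argument, (3.10) holds simultaneously on the segment. At its top, $\theta\prec\psi^{1/2}$. If $\delta$ is a sufficiently small multiple of $\tau$, continuity of $\theta$ forces $\theta\lesssim\psi$ throughout. Then (3.9) gives (3.3) on the segment. A bounded number of such steps completes the proof. ∎

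**Corollary 3.2.** *Let $\lambda_k,\mathbf u_k$ be the eigenvalues and unit eigenvectors of any of the above matrices.*

1. *For $h\ge1/\rho$, the number of $k$ with $|\lambda_k-E|\le h$ is $\prec\rho h$. For these $k$, $\|\mathbf u_k\|_\infty^2\prec h/\rho$. In particular, $\sum_k(|\lambda_k-E|+1/\rho)^{-1}\prec\rho$.*
2. *For $0<\tau\le\gamma$, we have $\rho^{-1}\operatorname{Im}\operatorname{Tr}G(z)-1\prec N^{-\tau/8}$, simultaneously for $|z-E|\le1$ and $\operatorname{Im}z\ge N^\tau/\rho$.*
3. *If $N^{\epsilon}\le K\le N^{-\epsilon}\rho$, then $K^{-1}\sum_k\delta_{\rho(\lambda_k-E)/K}$ converges vaguely to $dx/\pi$, outside events of probability $O(N^{-D})$ for every $D$.*

*Proof.* Part 1 is trivial for $h>N$. Otherwise take $\omega$ above $\omega_0$ with $\eta=N^\tau h$. Then $|z-E|\prec\eta$, so
$$\sum_{|\lambda_k-E|\le h}\mathbf u_k(i)^2\prec\eta\operatorname{Im}G_{ii}\prec\eta\,yq_i^2 .$$
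Now use $yq_i^2\le1/\rho$ and $\sum_iyq_i^2=\operatorname{Im}m\prec\rho$, and let $\tau$ be arbitrarily small. The last assertion of Part 1 follows by dyadic summation.

For Part 2, Lemma 2.3 gives $z=z(\omega)$ with $\operatorname{Im}m=y-\eta=\rho+O(\ell^3)$. Sum (3.3) over $u=v=e_i$ and use a net.

By Part 2, the Poisson integrals of the measures in Part 3 converge to those of $dx/\pi$ at every point of $\mathbb C_+$. This implies vague convergence. ∎

## 4. Adding a small Gaussian component

We return to the notation (2.1). Put $H_r=A+\sqrt{1-r}\,W+\sqrt r\,\Gamma$ and
$$K=\rho^{1/2},\qquad T=K^{1/10},\qquad r_*=T/\rho^2 .$$

**Proposition 4.1.** *For real $\varphi\in C_c^\infty(\mathbb R)$, the expectations of $\exp\big(i\sum_k\varphi(\rho(\lambda_k-E))\big)$ for $H_0$ and for $H_{r_*}$ differ by $o(1)$.*

*Proof.* Let $\epsilon=N^{-\delta}$ with $\delta>0$ small. Convolving $\varphi$ with the Poisson kernel of width $\epsilon$ changes it by at most $C\epsilon/(1+x^2)$. By Corollary 3.2(1), we may therefore replace the sum by
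$$f=\frac1{\pi\rho}\int\varphi(x)\operatorname{Im}\operatorname{Tr}G\Big(E+\frac{x+i\epsilon}\rho\Big)dx,\qquad G(z)=(H_r-z)^{-1}.$$

Apply (3.11) with $\omega_1$ above $\omega_0$ and $\eta_1=1/(\epsilon\rho)$. It shows that these resolvents satisfy (3.4) with $M=M(\omega_1)$, $y\sim\rho$ and $\phi=\epsilon^{-2}$. So (3.6) holds, also after changing one entry. In particular $\|Ge_a\|_2\lesssim\rho q_a$.

Let $X,Y$ denote any of the matrices $G$, $G^2/\rho$ or their complex conjugates, at possibly different $x$. Then
$$X_{ab}\lesssim\sqrt{q_aq_b},\qquad \sum_a|X_{aa}|\lesssim\rho,\qquad \sum_a|X_{aa}|^2\lesssim1 .$$
It follows that $\partial_{ij}^kf\lesssim(q_iq_j)^{k/2}$ for $1\le k\le4$, and so $\partial^4_{ij}e^{if}\lesssim q_i^2q_j^2$. By (3.2) and Gaussian integration by parts,
$$\frac d{dr}\mathbb Ee^{if}+\frac14\,\mathbb E\sum_{ij}\Xi_{ij}\,\partial_{ij}^2e^{if}\lesssim1 .$$
The sum is a combination, with bounded total weight, of expressions $\sum_{ij}\Xi_{ij}X_{ii}Y_{jj}$ and $\sum_{ij}\Xi_{ij}X_{ij}Y_{ij}$. By (2.3), those of the first kind are $\lesssim\rho$.

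For the second kind, write $X=\sum_k x_k\mathbf u_k\mathbf u_k^T$, where $x_k\lesssim(|\lambda_k-E|+1/\rho)^{-1}$, and similarly write $Y$ with coefficients $y_k$. Corollary 3.2(1) gives $\|X\|_{HS}\le\sum_k|x_k|\lesssim\rho$. It also shows that the part of $X$ with $|\lambda_k-E|>1$ has Hilbert–Schmidt norm $\lesssim\rho^{1/2}$. Since $\Xi$ has bounded entries, the terms involving this part of $X$ or of $Y$ contribute $\lesssim\rho^{3/2}$.

The remaining terms are
$$\sum_{|\lambda_k-E|,\,|\lambda_l-E|\le1}x_ky_l\,(\mathbf u_k\circ\mathbf u_l)^T\,\Xi\,(\mathbf u_k\circ\mathbf u_l),$$
where $\circ$ is the entrywise product. Here $\|\mathbf u_k\circ\mathbf u_l\|_1\le1$ and $\|\mathbf u_k\circ\mathbf u_l\|_2\prec\rho^{-1/2}$. By (2.3), this sum is also $\lesssim\rho^{3/2}$.

The total change of $\mathbb Ee^{if}$ is thus $\lesssim r_*\rho^{3/2}=\rho^{-9/20}$. This is $o(1)$ when $\delta$ is small enough. ∎

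## 5. Proof of Theorem 4

We use the following result.

**Theorem ([LSY, Theorem 2.2]).** *Fix $\delta,c,C>0$. Let $U$ be a deterministic diagonal $n\times n$ matrix with $\|U\|\le n^C$ and normalized Stieltjes transform $m_U$. Suppose that*
$$c\le\operatorname{Im}m_U(x+i\eta)\le C\quad\text{for }|x|\le L_*,\ \eta_*\le\eta\le10,$$
*where $n^{\delta-1}\le\eta_*\le n^{-\delta}$ and $L_*\le n^{-\delta}$. Let $n^\delta\eta_*\le t\le n^{-\delta}L_*^2$ and $|x|\le L_*/2$. Let $m_t$ be the Stieltjes transform solving $m_t(z)=m_U(z+tm_t(z))$. Then the correlation functions of $U+\sqrt{t/n}\,\Gamma$ at $x$, rescaled by $n\operatorname{Im}m_t(x)/\pi$, agree asymptotically with the rescaled GOE correlation functions, when integrated against smooth compactly supported functions.*

In particular, the rescaled point process converges to $\mathrm{Sine}_1$. The hypothesis concerns all scales up to the macroscopic one, and our matrices need not satisfy it. We therefore first remove the distant spectrum.

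Write $\rho(H_{r_*}-E)=\mathcal H=V+\sqrt T\,\Gamma$, where $V=\rho(A+\sqrt{1-r_*}\,W-E)$. Condition on $V$. By orthogonal invariance we may take $V=\operatorname{diag}(v_k)$. By Corollary 3.2 we may assume that
$$\sum_k\frac1{1+|v_k|}\le T^{1/4},\qquad \sum_k\operatorname{Im}\frac1{v_k-\zeta}=1+o(1)\quad\text{for }|\zeta|\le\rho,\ \operatorname{Im}\zeta\ge\sqrt T,\tag{5.1}$$
and that $n:=\#\{k:|v_k|\le K\}\sim2K/\pi$. Let block $1$ consist of these $n$ indices and block $2$ of the others.

**Step 1: the central block.** Apply the theorem with
$$U=V_{11}/n,\qquad \eta_*=\sqrt T/n,\qquad L_*=n^{-1/4},\qquad t=T/n.$$
Taking $\zeta=iK$ in (5.1) gives $\sum_{|v_k|>K}v_k^{-2}\le C/K$. Hence $\operatorname{Im}m_U(x+i\eta)=1+o(1)+O(\eta)$ in the required range. For $\eta\ge c$ the lower bound follows from $\|U\|\le2$.

To identify the density, note that $|tm_t|\le\sqrt t=o(L_*)$. As $\eta$ decreases from $1$ to $0$, the imaginary part of $x+i\eta+tm_t(x+i\eta)$ cannot reach $\eta_*$, since at that point it would be at least $ct>\eta_*$. Therefore $\operatorname{Im}m_t(x)=1+o(1)$.

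So the eigenvalues $\mu_k$ of $\mathcal H_{11}$ satisfy
$$\sum_k\delta_{(\mu_k-e)/\pi}\Rightarrow\mathrm{Sine}_1,\quad\text{uniformly in deterministic }|e|\le2T^{5/4}.\tag{5.2}$$

**Step 2: a form bound.** For deterministic $R\ge0$, Wick's formula gives $\mathbb E\operatorname{Tr}(R\Gamma)^4\le C(\operatorname{Tr}R)^2\operatorname{Tr}R^2$. For $R=(|V|+T^3)^{-1}$, this and (5.1) yield
$$\mathbb E\|\sqrt T\,R^{1/2}\Gamma R^{1/2}\|^4\le CT^{-1/4}.$$
With probability $1-o(1)$, therefore,
$$\pm\sqrt T\,\Gamma_{aa}\le\tfrac18(|V_{aa}|+T^3),\qquad a=1,2.\tag{5.3}$$
We work on these two events. Each depends only on its own block.

For $a=1$, the min-max principle gives $|\mu_k-v_k|\le\frac18(|v_k|+T^3)$, with both lists in increasing order.

For $a=2$ and real $|\lambda|\le K/4$, we get
$$\mathcal H_{22}-\lambda=|V_{22}|^{1/2}(\operatorname{sgn}V_{22}+F)|V_{22}|^{1/2},\qquad\|F\|\le\tfrac12.$$
So $G_2(\lambda)=(\mathcal H_{22}-\lambda)^{-1}$ exists, and
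$$\|G_2(\lambda)\|\le2/K,\qquad \operatorname{Tr}|G_2(\lambda)|\le2T^{1/4},\qquad \|G_2(\lambda)\|_{HS}^2\le4T^{1/4}/K .$$
Put $e=T\operatorname{Tr}G_2(0)$. It is independent of $\mathcal H_{11}$ and $|e|\le2T^{5/4}$, so (5.2) applies to it.

**Step 3: the Schur complement.** Fix $\lambda\in\mathbb R$. Put
$$B=\mathcal H_{11}-e-\lambda,\qquad \mathcal E=T\,\Gamma_{12}G_2(\lambda)\Gamma_{21}-e .$$
Let $\operatorname{neg}$ count negative eigenvalues. By additivity of inertia,
$$\operatorname{neg}(\mathcal H-\lambda)=\operatorname{neg}(\mathcal H_{22})+\operatorname{neg}(B-\mathcal E).$$

Condition on $\Gamma_{11}$ and $\Gamma_{22}$. In the eigenbasis of $B$, the block $\Gamma_{12}$ still has independent standard Gaussian entries. So each entry of $\mathcal E$ has second moment at most
$$CT^2\|G_2(\lambda)\|_{HS}^2+T^2|\operatorname{Tr}G_2(\lambda)-\operatorname{Tr}G_2(0)|^2\le C_\lambda T^{9/4}/K .$$
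Let $R=(|B|+1)^{-1}$. Step 2 gives $1+|v_k|\le CT^3(1+|\mu_k-e-\lambda|)$, so $\operatorname{Tr}R\le CT^{13/4}$. Consequently
$$\mathbb E\|R^{1/2}\mathcal ER^{1/2}\|_{HS}^2\le C_\lambda T^{35/4}/K\to0 .$$

For each fixed $\epsilon\in(0,\frac12)$ we thus have $\pm\mathcal E\le\epsilon(|B|+1)$ with probability $1-o(1)$. In that case $\operatorname{neg}(B-\mathcal E)=\operatorname{neg}B$, unless $B$ has an eigenvalue in $[-2\epsilon,2\epsilon]$. By (5.2), this exception has probability $O(\epsilon)+o(1)$.

Hence, with probability tending to one, $\mathcal H$ and $\mathcal H_{11}-e$ have the same number of eigenvalues in each of finitely many fixed bounded intervals. So the eigenvalue process of $\mathcal H/\pi$ converges to $\mathrm{Sine}_1$. Proposition 4.1 transfers this convergence to $H$. ∎

## 6. Proof of Theorem 1

**Moments imply (S).** Let $p=\min(1+\varepsilon,2)$. By concavity,
$$\operatorname{Tr}|X|^p\le\sum_i\big((X^2)_{ii}\big)^{p/2}\le\sum_{ij}|X_{ij}|^p .$$
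So the expected fraction of eigenvalues of $X$ with modulus above $\frac12N^{1-\gamma}$ is $O(N^{1-p(1-\gamma)})$. This tends to $0$ for small $\gamma$. If also $\gamma<\varepsilon$, Weyl's inequality gives (S) for $D+X$.

**Most energies are regular.** Assume (ND) and (S), and use (2.1). Since $\|W\|_{HS}\le CN$ and $\gamma<\frac12$, the Hoffman–Wielandt inequality shows that, with probability $1-o(1)$, all but $o(N)$ eigenvalues $a_k$ of $A$ satisfy $|a_k|\le2N^{1-\gamma}$. Fix a sequence of good environments with this property.

Consider the free convolution of the spectral distribution of $A$ with the semicircle law of variance $N$. By Biane [B], it has density $\rho(E)/(\pi N)$. Here $\rho(E)>0$ exactly when $z(\omega)=E$ has a solution $\omega(E)\in\mathbb C_+$. This solution is unique, and $\rho(E)=\operatorname{Im}\omega(E)$.

The semicircular summand has norm $2\sqrt N$. So, by Weyl's inequalities, the measure $\rho(E)\,dE$ has mass $o(N)$ outside $I=[-3N^{1-\gamma},3N^{1-\gamma}]$. Fix $\gamma'\in(\kappa,\gamma)$. The part of $I$ where $\rho<N^{\gamma'}$ has mass at most $6N^{1-\gamma+\gamma'}=o(N)$.

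The map $E\mapsto x=\operatorname{Re}\omega(E)$ is injective, because the equation $\operatorname{Tr}|M(x+i\rho)|^2=1$ determines $\rho$. Since $|1-z'|\le1$, we have $dx/dE=\operatorname{Re}(1/z')\ge\frac12$. Also $|\omega-E|=|m|\le\sqrt N$. Therefore
$$\int_{I\cap\{\rho\ge1\}}\operatorname{Tr}|M(\omega(E))|\,dE\le2\sum_k\int_{-N}^N\frac{dx}{|a_k-x-i|}\le CN\log N .$$
The part of this set where $\operatorname{Tr}|M|>\ell\rho$ thus has mass $O(N\log N/\ell)=o(N)$. We conclude that the set $\mathcal R$ of $\gamma'$-regular energies satisfies
$$\frac1{\pi N}\int_{\mathcal R}\rho(E)\,dE\to1.\tag{6.1}$$

**Averaging over the energy.** We may assume $0\le\Phi\le1$. Let $\Phi_j$ be the $j$-th summand in (1.1), with $\Phi_j=0$ for $j>N-J$. Let $\bar\Phi$ be the claimed limit. For $E\in\mathcal R$ and fixed $L$, put
$$S_L(E)=\frac1L\sum_j\Phi_j\,1\{0\le\rho(E)(\lambda_j-E)/\pi\le L\}.$$

By Corollary 3.2(3) with $K=J$, with probability $1-o(1)$ all indices counted here satisfy $j\le N-J$ and $\Delta_j=(1+o(1))\pi/\rho(E)$. By Theorem 4, $S_L(E)$ then converges in law to the corresponding average for $\mathrm{Sine}_1$ over $[0,L]$. By the ergodic theorem, that average tends to $\bar\Phi$ as $L\to\infty$. Hence
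$$\lim_{L\to\infty}\limsup_{N\to\infty}\ \sup_{E\in\mathcal R}\ \mathbb E\,(\bar\Phi-S_L(E))_+=0.\tag{6.2}$$

By Lemma 2.3, $\rho$ varies by a factor $1+o(1)$ within distance $1$ of a regular energy. Integrating each indicator therefore gives
$$\frac1\pi\int_{\mathcal R}S_L(E)\rho(E)\,dE\le(1+o(1))\sum_j\Phi_j .$$
With (6.1) and (6.2), this shows that $\mathbb E(\bar\Phi-N^{-1}\sum_j\Phi_j)_+\to0$. The same argument for $1-\Phi$ gives the opposite bound. ∎

## 7. Proof of Theorem 3

We must show that a *prescribed* bulk energy is regular. To do so, we extract signs at every scale and show that the Stieltjes transform barely changes from one scale to the next.

Write $\langle\cdot\rangle=N^{-1}\operatorname{Tr}$, $g(z)=\langle(H/a_N-z)^{-1}\rangle$ and $m_*=m_\alpha(E+i0)$.

**Proposition 7.1.** *At a bulk energy $E$, for every $\epsilon>0$,*
$$\sup_{a_N^{\epsilon-1}\le\eta\le1}|g(E+i\eta)-m_\alpha(E+i\eta)|\to0\quad\text{in probability.}$$

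*Proof.* Let $Z=(X-X')/2$ and $U(x)=\mathbb E[Z^2;|Z|\le x]$. By the characterization of domains of attraction [F, XVII.5], $U$ is regularly varying of index $2-\alpha<1$, and $NU(a_N)/a_N^2$ has a positive limit. Potter's bound gives $\beta<1$ such that $NU(ba_N)/a_N^2\ge cb^\beta$ for $C/a_N\le b\le1$.

Choose $\nu\in(0,\frac14)$ with $\beta(1+3\nu)<1-\nu$ and $(1-\epsilon)(1+3\nu)<1$. For small $\eta\ge a_N^{\epsilon-1}$ put
$$t=\eta^{1-\nu},\qquad b=\eta^{1+3\nu}.$$
Lemma 2.1 gives a decomposition $H/a_N=A+W$ as in (2.1), now with $s_{ij}\le b^2$ and $\mathbb Es_{ij}=t/N$ for $i\ne j$. This decomposition depends on $\eta$ and is used only in this proof. Note that $N\eta\ge1$ and $t/N\le b^2$.

Let $\overline{\mathbb E}$ average over the signs. For deterministic $z$ with $\operatorname{Im}z\ge\eta/2$, put
$$G=(A+W-z)^{-1},\qquad g=\langle G\rangle,\qquad \bar g=\overline{\mathbb E}g,\qquad \omega=z+t\bar g,\qquad M=(A-\omega)^{-1}.$$

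**Step 1: approximate subordination.** We show that, outside an event of probability $O(\eta^\nu)$,
$$|g|\le2|m_*|\quad\Longrightarrow\quad|g-\bar g|+|\bar g-\langle M\rangle|\le C\eta^\nu.\tag{7.1}$$
Below, $\mathcal N$ denotes nonnegative variables all of whose moments are $O(\eta^D)$ for every $D$, uniformly in $N$.

Let $\xi_i=\sum_j(s_{ij}-t/N)G_{jj}$. Setting row and column $i$ to zero changes $G$ by $O(1/\eta)$ in trace norm and makes it independent of $(s_{ij})_j$. We also have $\sum_j|G_{jj}|^2\le2N|g|/\eta$. Bernstein's inequality therefore gives
$$|\xi_i|\le\Theta_i\,b\sqrt{t/\eta}\,(1+|g|)^{1/2},$$
where $\Theta_i$ has bounded moments of every order. Put $r_i=\|Ge_i\|_2$, so that $r_i^2=\operatorname{Im}G_{ii}/\operatorname{Im}z$. Then
$$|\xi_i|\le\eta^{1+2\nu}(1+|g|)+\mathcal N,\qquad \sum_js_{ij}r_j^2\le C\eta^{-\nu}(1+|g|)+\mathcal N.\tag{7.2}$$

Since $b/\eta$ is small, changing one entry by at most $2b$ increases each $r_a$ by at most a factor $2$. By Taylor expansion, flipping $\sigma_{ij}$ changes $\operatorname{Tr}G$ by at most $Cb|(G^2)_{ij}|+Cs_{ij}r_ir_j/\eta$. The Efron–Stein inequality and (7.2) give
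$$\overline{\mathbb E}|g-\bar g|^2\le\frac{Cb^2}{N^2\eta^2}\,\overline{\mathbb E}\sum_ir_i^2\Big(1+\sum_js_{ij}r_j^2\Big)\le C\eta^{5\nu}\,\overline{\mathbb E}(1+|g|)^2+\mathcal N .$$
Absorbing the variance on the right, we get
$$\overline{\mathbb E}|g-\bar g|^2\le C\eta^{5\nu}(1+|\bar g|)^2+\mathcal N.\tag{7.3}$$

Next, apply (3.2) to $\bar g-\langle M\rangle=-\overline{\mathbb E}\langle(W+t\bar g)GM\rangle$. This gives
$$\bar g-\langle M\rangle=\frac1N\,\overline{\mathbb E}\Big[\sum_i\big(t(g-\bar g)+\xi_i\big)(GM)_{ii}+\sum_{ij}s_{ij}G_{ij}(GM)_{ji}+O\Big(\sum_{ij}s_{ij}^2\sup|\partial_{ij}^3(GM)_{ji}|\Big)\Big].$$
Put $p_i=\|Me_i\|_2$. We have $|G_{ac}|\le\sqrt{r_ar_c}$ and $|(GM)_{ai}|\le r_ap_i$. Counting indices gives $|\partial_{ij}^3(GM)_{ji}|\le Cr_j^2r_ip_i/\eta$. Also
$$N^{-1}\|r\|_2\|p\|_2\le2\eta^{-1}|g|^{1/2}|\langle M\rangle|^{1/2}.$$
By (7.2), up to terms $\mathcal N$, the three sums are at most $C\|r\|_2\|p\|_2$ times, respectively,
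$$t|g-\bar g|+\eta^{1+2\nu}(1+|g|),\qquad b^2/\eta,\qquad b^2\eta^{-1-\nu}(1+|g|).$$
With (7.3), we obtain
$$|\bar g-\langle M\rangle|\le C\eta^{3\nu/2}|\langle M\rangle|^{1/2}(1+|\bar g|)^{3/2}+\mathcal N .$$
By (7.3) and Chebyshev's inequality, $|g-\bar g|\le\eta^{2\nu}(1+|\bar g|)$ outside an event of probability $O(\eta^\nu)$. These two bounds imply (7.1).

**Step 2: one scale.** Fix a small $\theta>0$. Suppose that
$$|g(E+i\eta')-m_*|\le\tfrac12\operatorname{Im}m_*\quad\text{for all }\eta'\in[\eta,\sqrt\eta].\tag{7.4}$$
Since $|g'(z)|\le\operatorname{Im}g(z)/\operatorname{Im}z$, the function $g$ varies by at most $C\theta$ between $z_1=E+i\eta$ and $z_2=E+i(1-\theta)\eta$. Apply (7.1) at $z_1$, at $z_2$ and at $z_3=E+16i|m_*|t$, and use the corresponding subscripts. Constants below do not depend on $\theta$ or $\eta$.

From $\langle|M|^2\rangle=\operatorname{Im}\langle M\rangle/\operatorname{Im}\omega$ we get
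$$t\langle|M_1|^2\rangle=1+O(\eta^\nu),\qquad t\langle|M_3|^2\rangle\le\tfrac18 .$$
Moreover, $\operatorname{Im}\omega_1,\operatorname{Im}\omega_2\ge ct$ and $|\omega_1-\omega_3|\le C_1t$.

An eigenvalue $a$ of $A$ with $|a-\omega_1|\ge C_1t$ satisfies $|a-\omega_3|\le2|a-\omega_1|$. Such eigenvalues contribute at most $\frac12$ to $t\langle|M_1|^2\rangle$. The others therefore contribute at least $\frac13$, so $t^3\langle|M_1|^4\rangle\ge c$. It follows that
$$\operatorname{Re}(1-t\langle M_1^2\rangle)=1-t\langle|M_1|^2\rangle+2t(\operatorname{Im}\omega_1)^2\langle|M_1|^4\rangle\ge c .$$
Since $|\omega_1-\omega_2|\le C(\theta+\eta^\nu)t$, we also have $|1-t\langle M_1M_2\rangle|\ge c/2$ when $\theta$ and $\eta$ are small.

Subtracting the relations (7.1) at $z_1$ and $z_2$ gives
$$(\bar g_1-\bar g_2)(1-t\langle M_1M_2\rangle)=(z_1-z_2)\langle M_1M_2\rangle+O(\eta^\nu)=O(\eta^\nu).$$
Thus, outside an event of probability $O(\eta^\nu)$, (7.4) implies $|g(z_1)-g(z_2)|\le C\eta^\nu$. This statement involves only $H$, not the decomposition.

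**Step 3: summation.** Put $\eta_k=(1-\theta)^k\eta_0$. Choose $\eta_0$ so small that $\sum_k\eta_k^\nu\le\theta$ and $|m_\alpha(E+i\eta)-m_*|\le\theta$ for $\eta\le\sqrt{\eta_0}$. The global law gives uniform convergence on $[\eta_0,1]$, and hence (7.4) at $\eta_0$.

Apply Step 2 successively at $\eta_0,\eta_1,\dots$. Outside an event of probability $O(\theta)+o(1)$, the accumulated error stays below $C\theta$. So (7.4) persists, and $|g(E+i\eta)-m_*|\le C\theta$ for all $\eta\in[a_N^{\epsilon-1},\eta_0]$. Let $\theta\to0$. ∎

*Proof of Theorem 3.* A fixed non-constant law satisfies (ND). Rescale $X$ and $a_N$ so that (2.1) holds. Put $t=N/a_N^2$ and $g_A(z)=\langle(A/a_N-z)^{-1}\rangle$. For $\omega_0=a_N(E+t\zeta)$, the equation $z(\omega_0)=a_NE$ reads
$$\zeta=g_A(E+t\zeta).\tag{7.5}$$

*Infinite variance.* Here $t\to0$, and $t\ge a_N^{2\epsilon-1}$ for some $\epsilon>0$, because $\alpha>1$. The off-diagonal entries of $A$ are i.i.d. and differ from those of $H$ by a bounded amount. They lie in the same domain of attraction, with the same $a_N$. So Proposition 7.1 applies to $A$.

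The maps $\zeta\mapsto g_A(E+t\zeta)$ form a normal family on $\mathbb C_+$, and they converge in probability to $m_*$ on the imaginary axis. They therefore converge to $m_*$ locally uniformly, in probability. By Hurwitz's theorem, with probability $1-o(1)$, (7.5) has a solution $\zeta=m_*+o(1)$. Hence
$$\rho=(1+o(1))\,\pi\varrho_\alpha(E)\,N/a_N.\tag{7.6}$$
This is at least a positive power of $N$.

Proposition 7.1 also gives $\operatorname{Im}g_A(E+i\eta)\le C$ for $\eta\ge t$. By dyadic summation,
$$\operatorname{Tr}|M(\omega_0)|\le C(N/a_N)\log N\le\ell\rho.$$
So $a_NE$ is regular with probability $1-o(1)$, and Theorem 4 gives the claim.

*Finite variance.* We may take $a_N^2=N\operatorname{Var}X$. Then $t\le\frac12$ is constant, and $g_A$ converges locally uniformly, in probability, to the Stieltjes transform of the semicircle law of variance $1-t$. Since $m_*=-1/(E+m_*)$, the point $\zeta=m_*$ is an isolated solution of the limit of (7.5).

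Hurwitz's theorem again gives (7.6). Moreover, $\operatorname{Tr}|M(\omega_0)|\le N/\rho\le C\rho$. So $a_NE$ is regular and Theorem 4 applies.

By compactness, these conclusions hold simultaneously for all $E\in\mathcal K$. Apply Corollary 3.2(3) on a polynomial net of energies, and tile longer intervals by short ones. This gives the local semicircle law. Corollary 3.2(1) with $h=1/\rho$ gives the eigenvector bound. ∎

## 8. Proof of Theorem 2

Let $N_1=16$, $N_{k+1}=2^{N_k}$ and $d_k=\log^4N_k$. Put
$$X=\sum_kN_kd_kB_kU_k,$$
where all variables are independent, $B_k$ is Bernoulli with mean $1/N_k$, and $U_k$ is uniform on $[-1,1]$. For $p<1$,
$$\mathbb E|X|^p\le\sum_kN_k^{p-1}d_k^p<\infty.$$

Take $N=N_k$ and $d=d_k$. With probability $1-o(1)$, the terms of index above $k$ vanish in every entry. So we may take $H=V+Z$, where $V$ collects the terms of index $k$. The matrix $Z$ is independent of $V$ and has independent centered entries bounded by $\log^2N$.

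The nonzero entries of $V$ form a random graph with edge probability $1/N$. With probability $1-o(1)$ it has at least $cN$ isolated edges. Condition on such a graph. Each isolated edge $e$ gives eigenvalues $\pm x_e$ of $V$, and the $x_e$ are independent and uniform on $[0,Nd]$.

Fix a small $\delta>0$ and distinct isolated edges $e,f$. Condition on the event
$$x_e\ge Nd/2,\qquad 0<x_f-x_e<\delta d,$$
which has probability at least $c\delta/N$. Then $x_e$ has density at most $C/(Nd)$ and is independent of the other components of $V$. This has two consequences.

* For an absolute constant $c_1>0$, with probability at least $\frac34$, no eigenvalue of $V$ other than $x_e,x_f$ lies within $c_1d$ of $x_e$.
* The matrix $R=(|V-x_e|+d)^{-1}$ satisfies $\mathbb E\operatorname{Tr}R\le Cd^{-1}\log N$.

Since
$$\mathbb E\big[\|R^{1/2}ZR^{1/2}\|_{HS}^2\,\big|\,V\big]\le2(\log N)^4(\operatorname{Tr}R)^2,$$
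we have $\pm Z\le\delta(|V-x_e|+d)$ with probability $1-o(1)$. By the min-max principle, the ordered eigenvalues $v_j$ of $V$ then satisfy $|\lambda_j-v_j|\le\delta(|v_j-x_e|+d)$.

So, with conditional probability at least $\frac12$, we have $x_e=v_j$ and $x_f=v_{j+1}$ for some $j$, and, unless $j=N-1$,
$$\lambda_{j+1}-\lambda_j\le4\delta d,\qquad \lambda_{j+2}-\lambda_{j+1}\ge c_1d/2 .$$
Sum over the pairs $(e,f)$. The expected fraction of indices with $\lambda_{j+1}-\lambda_j\le C\delta(\lambda_{j+2}-\lambda_{j+1})$ is at least $c\delta-o(1)$, where $c,C$ do not depend on $\delta$.

If (1.1) held, it would follow that $\mathbb P(\mathsf g_1\le C\delta\,\mathsf g_2)\ge c\delta$ for all small $\delta$. But
$$\mathbb P(\mathsf g_1\le C\delta\,\mathsf g_2)\le\mathbb P(\mathsf g_1\le C\delta^{2/3})+\mathbb P(\mathsf g_2\ge\delta^{-1/3})=O(\delta^{4/3}),$$
a contradiction. ∎

## References

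* [A] A. Aggarwal, *Bulk universality for generalized Wigner matrices with few moments*, arXiv:1612.00421.
* [AGKW] M. Aizenman, F. Germinet, A. Klein, S. Warzel, *On Bernoulli decompositions for random variables, concentration bounds, and spectral localization*, Probab. Theory Related Fields (2009).
* [ALY] A. Aggarwal, P. Lopatto, H.-T. Yau, *GOE statistics for Lévy matrices*, arXiv:1806.07363.
* [B] P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. (1997).
* [BCC] C. Bordenave, P. Caputo, D. Chafaï, *Spectrum of large random reversible Markov chains: heavy-tailed weights on the complete graph*, Ann. Probab. 39 (2011).
* [BG] G. Ben Arous, A. Guionnet, *The spectrum of heavy tailed random matrices*, Comm. Math. Phys. (2008).
* [BS] Z. Bai, J. Silverstein, *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed., Springer, 2010.
* [BY] P. Bourgade, H.-T. Yau, *The eigenvector moment flow and local quantum unique ergodicity*, Comm. Math. Phys. (2017).
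* [CEH] G. Cipolloni, L. Erdős, J. Henheik, *On a Rosenzweig–Porter-type model*, arXiv:2607.02446.
* [EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *Spectral statistics of Erdős–Rényi graphs II*, Comm. Math. Phys. (2012).
* [EY] L. Erdős, H.-T. Yau, *A Dynamical Approach to Random Matrix Theory*, AMS, 2017.
* [F] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
* [GNT] F. Götze, A. Naumov, A. Tikhomirov, *Local semicircle law under fourth moment condition*, J. Theoret. Probab. (2020).
* [GT] F. Götze, A. Tikhomirov, *Rate of convergence of the empirical spectral distribution function to the semi-circular law*, arXiv preprint, July 2014.
* [HKR] Y. He, A. Knowles, R. Rosenthal, *Isotropic self-consistent equations for mean-field random matrices*, Probab. Theory Related Fields (2018).
* [J] K. Johansson, *Universality for certain Hermitian Wigner matrices under weak moment conditions*, arXiv:0910.4467.
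* [LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. (2019), arXiv:1609.09011.
* [M] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.
* [TBT] E. Tarquini, G. Biroli, M. Tarzia, *Level statistics and localization transitions of Lévy matrices*, Phys. Rev. Lett. (2016).
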